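\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\mathfrak{k}}
\newcommand{\al}{\mathfrak{a}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
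\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Fourier-Mukai transforms and birational maps]
{Fourier-Mukai transforms and the birational maps of moduli spaces of sheaves on abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be an abelian surface over a field $\kk$, and $v$ a primitive Mukai vector with $\la v^2\ra>0$. For a general polarization $H$, the moduli space $M_H(v)$ of stable sheaves is smooth and projective of dimension $\la v^2\ra+2$. An equivalence $\D(X)\to\D(X')$ may destroy the stability of every member of $M_H(v)$. Nevertheless $M_H(v)$ and $M_{H'}(v')$ are birational as soon as the equivalence sends $v$ to $\pm v'$. This is due to Yoshioka \cite{Y2} for $\kk=\C$. Minamide, Yanagida and Yoshioka \cite{MYY} proved it over an arbitrary field by crossing walls for Bridgeland's stability conditions.

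In this paper, we shall prove the converse over an arbitrary field, and determine all the birational maps. By a \emph{Fourier-Mukai functor} we mean an equivalence, or the composite of an equivalence with the derived dual. The group $X'\times\hX'$ acts on $M_{H'}(v')$, and we have the Albanese map $\al:M_H(v)\to X\times\hX$. Assume that $\la v^2\ra\geq6$. Our main result (Theorem~\ref{thm:main}) says that every birational map $f:M_H(v)\dashrightarrow M_{H'}(v')$ over $\kk$ is given, outside a subset of codimension two, by
\[
f(E)=\psi(\al(E))\cdot\Phi(E)
\]
for a unique Fourier-Mukai functor $\Phi$ and a unique homomorphism $\psi:X\times\hX\to X'\times\hX'$, both defined over $\kk$. Hence \emph{the two moduli spaces are birational if and only if a Fourier-Mukai functor sends $v$ to $v'$} (Corollary~\ref{cor:main}). There is no restriction on the characteristic, and $\kk$ need not be perfect.

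The bound on $\la v^2\ra$ is exact. For $\la v^2\ra=4$, the pair $(\Phi,\psi)$ exists after a separable extension of degree at most two, and we give an example over a number field where the criterion fails without this extension. For $\la v^2\ra=2$ it fails even over $\C$. As in the theorem of \cite{MYY}, only primitive Mukai vectors are treated.

Much is known over $\C$. For $K3$ surfaces the corresponding criterion is due to Bayer and Macr\`i \cite[Cor.~1.3]{BM2}. For abelian surfaces, Yoshioka \cite{Y3} described the movable cones of the fibers of $\al$ and decided when $M_H(v)$ is birational to a moduli space of rank one sheaves. Using the monodromy group computed by Markman \cite{Ma2} and Mongardi \cite{Mo}, Dutta, Mattei, Muller and Nuer \cite{DMMN} gave a birationality criterion for manifolds of Kummer type. Chen, Li and Zhang \cite{CLZ} lifted the birational automorphisms of the fibers to Fourier-Mukai functors. The automorphisms acting trivially on the second cohomology were found in \cite{BNS} and \cite{HT}, and automorphisms of Hilbert schemes with $\psi\neq0$ appear in \cite{Sa} and \cite{Gi}. So for $\kk=\C$ and $\la v^2\ra\geq6$ our theorem is close to known results.

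The complex results depend on the global Torelli theorem for hyperk\"ahler manifolds, which is not available in characteristic $p$. The existing work on these moduli spaces in characteristic $p$, such as \cite{FL} and \cite{Ya}, imposes conditions on $p$ or on the Hodge numbers. Moreover the fibers of $\al$ may be singular if $p$ divides $\la v^2\ra/2$. We work with the whole moduli space and replace the Torelli theorem by two arguments. First, we apply Markman's formula for the diagonal \cite{Ma1} to families of arbitrary $K$-theory classes. This determines the integral cohomology in low degrees at every prime, including $p$. Second, we deform automorphisms by a crystalline version of Moser's method. It is modelled on the use of crystalline periods for $K3$ surfaces (cf.\ \cite{De}); see \cite{BTT} for a recent application of such periods to unobstructedness.

The paper is organized as follows. In \S\,\ref{sect:FM}, we characterize the isometries induced by Fourier-Mukai functors and recall Bridgeland's stability. In \S\,\ref{sect:coh}, we compute the cohomology of $M_H(v)$ in low degrees. In \S\,\ref{sect:aut}, we show that the automorphisms acting trivially on $H^1$ and $H^2$ form the group $X\times\hX$ (Theorem~\ref{thm:aut}). In \S\,\ref{sect:bir}, we reduce birational maps to isomorphisms by wall crossing, prove the main theorem, and give the examples. The appendix \S\,\ref{sect:app} treats the descent to the ground field.

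\section{Fourier-Mukai functors and stability conditions}\label{sect:FM}

\subsection{Preliminaries}

We denote by $A^*_{\alg}(X)=\Z\oplus\NS(X)\oplus\Z\varrho_X$ the group of Mukai vectors $v(E)=\ch E$, $E\in K(X)$, with the pairing $\la x,y\ra=(x_1,y_1)-x_0y_2-x_2y_0$.

A \emph{triple} $(X,H,v)$ consists of an abelian surface over $\kk$, the Mukai vector $v$ of a sheaf with $\la v^2\ra=2n>0$, and an ample divisor $H$, such that over $\overline\kk$ the vector $v$ is primitive and $H$ is general with respect to $v$. Thus semi-stable sheaves are geometrically stable, and $M:=M_H(v)$ is smooth and projective. We assume $n\geq2$ except in Example~\ref{ex:2}. The objects attached to a second triple carry a prime.

We set $A:=X\times\hX$. It acts on $\D(X)$ and on $M$ by translations and tensor products. Let $B$ be another copy of $X\times\hX$. We fix $E_0\in K(X)$ with $v(E_0)=v$ and set
\[
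\al:M\to B,\qquad \al(E):=\bigl(\det(\widehat E-\widehat E_0),\ \det(E-E_0)\bigr),
\]
where $\widehat E$ is the Fourier transform by the Poincar\'e bundle. There is a homomorphism $\mu:A\to B$ with $\al(a\cdot E)=\al(E)+\mu(a)$.

\begin{fct}\label{fct:FM}
\begin{enumerate}
\item[(1)] \textup{(\cite[Thm.~5.4.1]{MYY})} If an equivalence sends $v$ to $\pm v'$, then there is a birational map $M\dashrightarrow M'$ which is given by a Fourier-Mukai functor on a dense open set.
\item[(2)] \textup{(Mukai; see \cite[\S\,5.2, \S\,6.2]{MYY})} Let $\kk=\overline\kk$. If $\la u^2\ra=0$ and $\la u,u'\ra=1$ for some $u'\in A^*_{\alg}(X)$, then there are an abelian surface $X_1$ and an equivalence $\D(X)\to\D(X_1)$ sending $u$ to $\varrho_{X_1}$.
\item[(3)] \textup{(\cite[\S\,2, \S\,3]{Or})} The kernel of an equivalence $\Phi$ is a sheaf up to shift. There is an isomorphism $g_\Phi:A\to A'$ such that $\Phi(a\cdot E)\cong g_\Phi(a)\cdot\Phi(E)$, in families up to a line bundle on the base. It preserves the homomorphism $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right):A\to\widehat A$.
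\end{enumerate}
\end{fct}

In any characteristic, a birational map of smooth projective varieties with trivial canonical bundles is an isomorphism in codimension one. It is an isomorphism if it identifies two ample classes, or two relatively ample classes over a common base.

From now on until the end of \S\,\ref{subsect:construct}, $\kk$ is algebraically closed of characteristic $p\geq0$.

\subsection{The action on the cohomology}

Let $\Lambda$ be one of the rings $\Z_\ell$ ($\ell\neq p$) or, if $p>0$, the ring $W=W(\kk)$. Let $F$ be its fraction field and $\kappa$ its residue field. We write $H^*(Y,\Lambda)$ for the \'etale or the crystalline cohomology, omit Tate twists, and set $H^*(Y):=H^*(Y,\Lambda)\otimes F$. A class is \emph{integral} if it comes from $H^*(Y,\Lambda)$. A system of linear maps, one for each $\Lambda$, is \emph{algebraic} if it is induced by a single correspondence with rational coefficients. An element of $A^*_{\alg}(X)_\Q$ which is integral for all $\Lambda$ belongs to $A^*_{\alg}(X)$ (cf.\ \cite[3.5]{De}). The same holds for homomorphisms of abelian varieties.

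The module $V:=H_1(A,\Lambda)=H_1(X,\Lambda)\oplus H^1(X,\Lambda)$ acts on $H^*(X,\Lambda)$ by contraction and cup product. With suitable signs, this is the action given by the $H^1(A)$-component of the Chern character of the family $\{a\cdot E\}_{a\in A}$.

\begin{defn}
The maximal isotropic subspaces of $H^{\ev}(X)$ for the form $\la x^2\ra/2$ fall into two connected families. The subspaces $uH^{\odd}(X)$ with $u\neq0$ and $u^2=0$ belong to one of them. A similitude $H^{\ev}(X)\to H^{\ev}(X')$ is \emph{proper} if it respects this family.
\end{defn}

An isometry of $H^{\ev}(X)$ is proper if and only if its determinant is $1$. For an integral isometry, properness can be checked over $\kappa$.

\begin{lem}\label{lem:FM-integral}
An equivalence induces an isomorphism $H^*(X,\Lambda)\to H^*(X',\Lambda)$. A Fourier-Mukai functor induces a proper integral isometry of the even parts.
\end{lem}

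\begin{proof}
For an equivalence $\Phi$, Fact~\ref{fct:FM}~(3) gives $\Phi\circ u=g_\Phi(u)\circ\Phi$ on $H^*(X)$. Hence $\Phi$ is proper. Since $V$ generates the endomorphism algebra of $H^*(X,\Lambda)$, the image of this lattice is a multiple of $H^*(X',\Lambda)$. The factor is a unit, since $\Phi$ is an isometry. The claim for the dual is clear.
\end{proof}

The converse is known over $\C$ (\cite{Sh}, \cite{CLZ}). We follow Shioda's idea, whose $\ell$-adic and $p$-adic forms were studied by Li and Zou \cite{LZ}.

\begin{prop}\label{prop:torelli}
Let $\gamma:H^{\ev}(X,\Lambda)\to H^{\ev}(X',\Lambda)$ be an algebraic system of proper isometries. Then $\gamma$ is induced by a Fourier-Mukai functor.
\end{prop}

\begin{proof}
The map $\gamma$ sends $A^*_{\alg}(X)$ onto $A^*_{\alg}(X')$. By Fact~\ref{fct:FM}~(2) and Lemma~\ref{lem:FM-integral} we may assume that $\gamma(\varrho_X)=\varrho_{X'}$, and after a twist by a line bundle that $\gamma(1)=1$. The restriction $\gamma_2$ of $\gamma$ to $H^2=\wedge^2H^1$ preserves the family of subspaces $e\wedge H^1$. Hence $\gamma_2=c\wedge^2\phi$, where $c\in F^\times$ and $\phi:H^1(X)\to H^1(X')$ is unique up to a scalar.

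We show that $\phi$ may be taken algebraic. Regard $\gamma_2$ as the map $c(\phi\otimes\phi)(1-\mathrm{flip})$ of tensor squares. For $\chi:H^1(X')\to H^1(X)$, the partial trace of $(1\otimes\chi)\gamma_2$ is
\[
\tau(\chi)=c\bigl(\tr(\chi\phi)\phi-\phi\chi\phi\bigr).
\]
Define $\tau'$ from $\gamma_2^{-1}$ in the same way. For $\chi:H^1(X)\to H^1(X')$ we get
\begin{equation}\label{eq:tau}
\tau\tau'(\chi)-\chi=2\tr(\phi^{-1}\chi)\,\phi .
\end{equation}
These are operations on correspondences. So if $\chi$ comes from $\Hom(X',X)$, the left hand side comes from an element of $\Hom(X',X)_\Q$ which is independent of $\Lambda$. Fix $\ell\neq p$. The Galois group of a finitely generated field of definition fixes $\gamma_2$, so it acts on $\phi$ by signs. By the theorem of Tate, Zarhin, Mori and Faltings (\cite{MB}, \cite{FW}), $\phi\in\Hom(X',X)\otimes\Q_\ell$. Hence \eqref{eq:tau} is non-zero for some $\chi\in\Hom(X',X)$.

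Thus we may take for $\phi$ a primitive element of $\Hom(X',X)$, the same for all $\Lambda$. Computing the trace of $\gamma_2^{-1}\wedge^2\phi$, we see that $c$ is rational and independent of $\Lambda$. Since $c\wedge^2\phi$ is an isomorphism over $\Lambda$, the four elementary divisors of $\phi$ are equal. They are units, as $\phi$ is primitive. So $\phi$ is an isomorphism and $c=\pm1$. Therefore $\gamma$ is induced by $\phi^*$ or by its composite with the dual.
\end{proof}

\subsection{Stability conditions}

We write $v^\perp\subset H^{\ev}(X,\Lambda)$ and $v^\perp_{\alg}\subset A^*_{\alg}(X)$ for the orthogonal complements. Let $x\in v^\perp_{\alg}\otimes\R$ with $\la x^2\ra>0$. The plane $\R x+\R v$ is spanned by the real and imaginary parts of $e^{\beta+\sqrt{-1}\omega}$ for a unique $(\beta,\omega)$ with $\omega$ ample. Let $\sigma_x$ be Bridgeland's stability condition $\sigma_{(\beta,\omega)}$, and $M_x(v)$ the moduli space of $\sigma_x$-stable objects with Mukai vector $v$, up to even shifts. The hyperplanes $w^\perp$ with $w\in A^*_{\alg}(X)$, $\la w^2\ra\geq0$ and $0<\la v,w\ra<2n$ are called \emph{walls}. They are locally finite, and $x$ is \emph{general} if it lies on no wall.

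For a family $\cF$ over $Y$, we denote by $\theta(x)\in H^2(Y)$ the degree two part of $\la x,\ch\cF\ra$. Under a Fourier-Mukai functor $\Phi$, the class $\theta(x)$ corresponds to $\theta(\Phi(x))$ in the covariant case and to $-\theta(\Phi(x))$ in the contravariant case.

\begin{fct}\label{fct:stab}
\begin{enumerate}
\item[(1)] Stability is open in $x$ and in families. For general $x$, semi-stable objects with Mukai vector $v$ are stable, and $M_x(v)$ depends only on the chamber of $x$. We have $M_H(v)=M_h(v)$ for some general rational $h$.
\item[(2)] A Fourier-Mukai functor $\Phi$ sends $\sigma_x$-(semi-)stable objects to $\sigma_{\Phi(x)}$-(semi-)stable objects.
\item[(3)] One of the two components of $\{\la x^2\ra>0\}$, denoted by $P^+(v)$, has the following property. For $x\in P^+(v)$ and a family of $\sigma_x$-semi-stable objects over a projective curve, $\deg\theta(x)\geq0$, with equality if the general members are $S$-equivalent.
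\end{enumerate}
\end{fct}

For (1) and (2) see \cite[\S\,9, \S\,10, \S\,15]{Br}, and \cite{MYY}, \cite{MYY2} for arbitrary fields; the parametrization by $x$ is that of \cite{Y3}. Part (3) is the positivity lemma of \cite{BM1}, which holds in any characteristic by \cite[Thm.~21.25]{BLM}. We always take $h\in P^+(v)$.

A triple is \emph{normalized} if $r:=\rk v>0$, $H$ is primitive, $c_1(v)\in\Z H$, and $H$ is orthogonal to no divisor $D$ with $-r^2n/2\leq(D^2)<0$. The last condition is open in families and implies that $H$ is general \cite[\S\,4.C]{HL}. The next lemma is an untwisted version of a result of \cite{MYY2}.

\begin{lem}\label{lem:model}
For general $x$, an equivalence identifies $M_x(v)$ with the moduli space of a normalized triple $(X_1,H_1,v_1)$. If $\rk\NS(X)\geq2$, then $(H_1^2)$ can be taken arbitrarily large, with $\rk v_1$ fixed.
\end{lem}

\begin{proof}
The set of $\beta\in\NS(X)_\R$ such that $(e^\beta)^\perp$ meets the chamber of $x$ is open and non-empty. It contains a point $\xi/q$, where $q$ is a large prime not dividing $(\xi^2)$. We apply Fact~\ref{fct:FM}~(2) to $u=(q^2,q\xi,(\xi^2)/2)$. Then we may assume that $x$ is rational, $\la x,\varrho_X\ra=0$ and $\rk v>0$. Now $-v$ has the same phase as the point sheaves. The $\mu$-semi-stable sheaves with Mukai vector $v$ are $\sigma_x$-semi-stable, and the stable objects of this phase with non-zero rank are shifts of $\mu$-stable vector bundles. So $M_x(v)$ parametrizes all $\mu$-semi-stable sheaves with respect to $\omega$, and these are $\mu$-stable. This remains true for the polarizations near $\omega$. Twisting by line bundles, we can place the ray of $c_1(v)$ in a dense subset of these polarizations, and we take its primitive generator as $H_1$. A compact set of ample rays contains only finitely many vectors of bounded square, which gives the last claim.
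\end{proof}

\section{The cohomology of the moduli spaces}\label{sect:coh}

\subsection{Tautological classes}\label{subsect:taut}

A \emph{family} over a smooth projective variety $Y$ will mean any class $\cF\in K(X\times Y)$. It defines a morphism $\al_\cF:Y\to B$ up to translation. For a linear form $y$ on $H^*(X)$, let $\theta_i(y)\in H^i(Y)$ be the degree $i$ part of $(y\otimes1)\ch\cF$. We identify $H^{\ev}(X,\Lambda)$ with its dual by the Mukai pairing. We identify the dual of $H^{\odd}(X,\Lambda)$ with $H^1(B,\Lambda)$, so that $\theta_1(s)=\al_\cF^*s$.

\begin{lem}\label{lem:theta-integral}
If $y$ is integral and $i\leq3$, then $\theta_i(y)$ is integral.
\end{lem}

\begin{proof}
Superscripts denote K\"unneth components. The Fourier transform exchanges $H^j(X,\Lambda)$ and $H^{4-j}(\hX,\Lambda)$. So it is enough to consider $c_1$ and
\[
\ch_2^{2,2}=c_1^{2,0}c_1^{0,2}+\tfrac12(c_1^{1,1})^2-c_2^{2,2},\qquad
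\ch_2^{1,3}=c_1^{1,1}c_1^{0,2}-c_2^{1,3}.
\]
The class $\frac12(c_1^{1,1})^2$ is the pull-back of an integral class on $X\times\hX$.
\end{proof}

Assume that the triple is normalized. The universal sheaf may be twisted. We take a Severi-Brauer scheme $\pi:\tM\to M$, of relative dimension $N>0$, such that $X\times\tM$ carries an untwisted universal family $\cE$ whose restrictions to the fibers are of the form $E\boxtimes\cO(1)$. We fix an integral $y_0$ with $\la y_0,v\ra=1$, and $t\in H^2(\tM,\Lambda)$ representing $\theta_2(y_0)$. Then $\pi_*(t^N\pi^*\alpha)=\alpha$, so a class on $M$ is integral if its pull-back is. A polynomial in the $\theta_i(y)$ which is unchanged when the family is twisted by a line bundle defines a class on $M$. An example is $\theta(x)=\theta_2(x)$ for $x\in v^\perp$. For a family $\cF$ over $Y$ we set
\[
W_\cF:=-\mathbf{R}p_{Y\times\tM*}(\cF^\vee\otimes\cE)\in K(Y\times\tM).
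\]

\begin{fct}\label{fct:char0}
\begin{enumerate}
\item[(1)] $M$ is irreducible with trivial canonical bundle, and
\begin{equation}\label{eq:fujiki}
\int_M\theta(x)^{2n-2}\,\al^*[\mathrm{pt}]=n(2n-3)!!\,\la x^2\ra^{n-1},\qquad x\in v^\perp .
\end{equation}
\item[(2)] $c_{2n+2}(W_\cE)$ is the class of $\tM\times_M\tM$ in $\tM\times\tM$.
\item[(3)] Let $n\geq3$ and $\overline H{}^*:=H^*(M)/(H^1(M))$. Then $H^*(M)\cong H^*(B)\otimes\overline H{}^*$, $\dim\overline H{}^2=7$ and $\dim\overline H{}^3=8$. A graded algebra automorphism of $\overline H{}^*$ which is trivial on $\overline H{}^2$ acts on $\overline H{}^3$ by $\pm1$.
\end{enumerate}
\end{fct}

Indeed $(X,H)$ lifts to characteristic zero \cite{NO}, and so does $M$ \cite[\S\,5.2]{MYY}. By the comparison theorems we may work over $\C$. There (1) is \cite[Thm.~0.1, 0.2]{Y1}. For $n=2$ see \cite[Prop.~1]{MO}, which extends from algebraic $x$ to all $x$ by deforming $(X,H)$. Part (2) is \cite[Thm.~1, \S\,3]{Ma1}. It holds even in the integral Chow group: $W_\cE$ is a vector bundle of rank $2n$ outside the irreducible subvariety $\tM\times_M\tM$, so $c_{2n+2}$ is a multiple of its class, and the multiplicity is seen in cohomology. In (3), $\overline H{}^*$ is the part of the cohomology of a fiber $K$ of $\al$ which is invariant under $\ker\mu$. It contains $H^2(K)$ and $H^3(K)$ \cite{Ma2}. The latter is the spin representation of the algebra $\mathfrak{so}(H^2(K))$ obtained from the Lefschetz operators \cite{GKLR}. So the automorphism acts on it by a scalar, and this scalar preserves the Lefschetz pairing.

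For a family $\cF$ over $Y$ with Mukai vector $v$, we define
\begin{equation}\label{eq:eta}
\eta_\cF:H^i(M,\Lambda)\to H^i(Y,\Lambda),\qquad
\eta_\cF(\alpha):=p_{Y*}\bigl(c_{2n+2}(W_\cF)\cdot t^N\pi^*\alpha\bigr).
\end{equation}
It commutes with pull-back in $Y$, and $\eta_\cE=\pi^*$ by Fact~\ref{fct:char0}~(2).

\begin{prop}\label{prop:integral}
\begin{enumerate}
\item[(1)] $\al^*:H^1(B,\Lambda)\to H^1(M,\Lambda)$ is an isomorphism. Hence $\al$ is the Albanese map.
\item[(2)] The integral classes in $H^2(M)$ form the module $\theta(v^\perp)\oplus\al^*H^2(B,\Lambda)$. The projection to $v^\perp$ is algebraic.
\item[(3)] Let $n\geq3$, and let $s_1,\dots,s_8$ be a basis of $H^1(B,\Lambda)$. If $\sum_i\theta(x_i)\,\al^*s_i+\al^*\beta$ is integral, where $x_i\in v^\perp\otimes F$ and $\beta\in H^3(B)$, then all $x_i$ are integral.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T^*$ be the free graded commutative $F$-algebra on the symbols $\theta_i(y)$, $i\geq1$, which are linear in $y$, where $y$ has the parity of $i$. Let $\alpha\in H^j(M)$. By the Grothendieck-Riemann-Roch theorem there is $\widetilde\alpha\in T^j$, independent of $\cF$, whose value on any family $\cF$ with Mukai vector $v$ is $\eta_\cF(\alpha)$. Its value on $\cE$ is $\pi^*\alpha$. If $\alpha$ is integral, then all its values are integral.

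We use two families with Mukai vector zero. The first is
\[
\cF_1:=[\cO_x]-[\cO_0]+[L]-[\cO_X],\qquad (x,L)\in Y_1:=X\times\hX .
\]
The map $\al_{\cF_1}$ is an isomorphism. The second is
\[
\cF_2:=[\cO_X]\boxtimes([\cO(1,0)]-1)+[\cO_0]\boxtimes([\cO(0,1)]-1)
+[\cO_{x+x'}]-[\cO_x]-[\cO_{x'}]+[\cO_0]
\]
over $Y_2:=\mathbb P^1\times\mathbb P^1\times X\times X$. For this family $\theta_1=0$, and $\theta_2:H^{\ev}(X,\Lambda)\to H^2(Y_2,\Lambda)$ is a split injection, because $\wedge^2H^1\to H^1\otimes H^1$ is one. Let $\alpha$ be integral. We evaluate $\widetilde\alpha$ on $E_0+\cF_1+\cF_2$ over $Y_1\times Y_2$.

If $j=1$, then $\widetilde\alpha=\theta_1(s)$, and the restriction to $Y_1$ shows that $s$ is integral. If $j=2$, then $\widetilde\alpha=\theta_2(y)+\al^*\beta$. The restriction to $Y_2$ shows that $y$ is integral. Then Lemma~\ref{lem:theta-integral} and the restriction to $Y_1$ show that $\beta$ is integral. We have $y\in v^\perp$, since $\pi^*\alpha$ is trivial on the fibers of $\pi$. By \eqref{eq:fujiki}, $\al$ is surjective and the sum in (2) is direct. Polarizing \eqref{eq:fujiki}, we recover $y$ from the linear form $x\mapsto\int\alpha\,\theta(x)\theta(h)^{2n-4}\al^*[\mathrm{pt}]$, so the projection is algebraic. This proves (1) and (2).

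For (3), the evaluation $T^3\to H^3(\tM)=H^3(M)\oplus tH^1(M)$ is surjective. Both sides have dimension $128$ by Fact~\ref{fct:char0}~(3), so it is bijective. Thus $\widetilde\alpha$ is the given expression. Its component in $H^1(Y_1)\otimes H^2(Y_2)$ shows that the $x_i$ are integral.
\end{proof}

By Lemmas~\ref{lem:FM-integral} and \ref{lem:model}, Fact~\ref{fct:char0} and Proposition~\ref{prop:integral} hold for every $M_x(v)$ with $x$ general. In particular $\NS(M_x(v))_\Q=\theta(v^\perp_{\alg})_\Q\oplus\al^*\NS(B)_\Q$. By Fact~\ref{fct:stab}~(3), $\theta$ maps the open chamber of $x\in P^+(v)$ to nef classes. Therefore
\begin{equation}\label{eq:ample}
\theta(x)\text{ is ample on }M_x(v)\text{ relative to }B.
\end{equation}

\subsection{The first de Rham cohomology}

In this subsection $p>0$ and the triple is normalized.

\begin{lem}\label{lem:hilb}
Let $\widetilde X$ be the blow-up of $X$ at distinct points $x_2,\dots,x_m$, and $j:\widetilde X\to X^{[m]}$ the map $x\mapsto x+x_2+\dots+x_m$. Then $j^*$ is injective on $H^1_{\dR}$.
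\end{lem}

\begin{proof}
The composite of $j$ with the sum map $X^{[m]}\to X$ is bijective on $H^1_{\dR}$, $H^0(\Omega^1)$ and $H^1(\cO)$. So it suffices to show that $j^*$ is injective on the last two groups. A $1$-form on $X^{[m]}$ gives a symmetric form on $X^m$, hence it comes from the sum map. Let $Q$ be the kernel of $j^*$ on $H^1(\cO)$. The kernel of the Frobenius on $H^1(\cO)$ is $H^0(d\cO)\subset H^0(\Omega^1)$, so the Frobenius is injective on $Q$. Thus $Q$ is spanned by the classes of \'etale $\Z/p$-coverings which split on $\widetilde X$. But $\pi_1(\widetilde X)\to\pi_1(X^{[m]})$ is surjective, by specialization from characteristic zero. Hence $Q=0$.
\end{proof}

\begin{prop}\label{prop:dR}
$\al^*$ is bijective on $H^1_{\dR}$ and on $H^1(\cO)$.
\end{prop}

\begin{proof}
We use \eqref{eq:eta} in de Rham cohomology, with the reduction of the crystalline class $t$. Let $\alpha\in H^1_{\dR}(M)$, and take for $E_0$ a member of $\cE$. For any family $\cF$ over $Y$ and $y\in Y$, we set
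\[
\nu(\cF):=\eta_{E_0+\cF-\cF_y}(\alpha)-\al_\cF^*\beta\in H^1_{\dR}(Y),
\]
where $\beta\in H^1_{\dR}(B)$ is chosen so that $\nu(\cF_1)=0$. Since $H^1_{\dR}(Y\times Y)=H^1_{\dR}(Y)^{\oplus2}$, the class $\nu(\cF)$ is independent of $y$ and additive in $\cF$. It also commutes with pull-back. It vanishes on
\begin{enumerate}
\item[(i)] families of points and pull-backs of the Poincar\'e bundle, by the choice of $\beta$;
\item[(ii)] families $G\boxtimes L$ with $G\in K(X)$ and $L\in\operatorname{Pic}(Y)$, since they are pulled back from a product of two projective spaces;
\item[(iii)] flat families of finite subschemes.
\end{enumerate}
For (iii) we use Lemma~\ref{lem:hilb}. The pull-back of the universal subscheme to $\widetilde X$ is the sum of a family of points and of the families $\cO_{x_i}\boxtimes\cO(-C_i)$, where $C_i$ are the exceptional curves.

If $Y$ is a curve, these classes generate $K(X\times Y)$. Indeed they generate it modulo the classes of integral curves and points, and such a class is of type (iii) if it dominates $Y$ and is a combination of type (ii) otherwise. Hence $\nu(\cE)=\pi^*(\alpha-\al^*\beta)$ vanishes on every smooth curve in $\tM$. The restriction of $H^1_{\dR}$ to a complete intersection of sufficiently ample divisors is injective, so $\alpha=\al^*\beta$. Since $\dim H^1_{\dR}(M)\geq b_1(M)=8$, the first claim holds.

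In particular $\al^*$ is injective on $H^0(B,\Omega^1)$. The second claim follows by comparing, for $B$ and $M$, the exact sequences $0\to H^1(\cO)^{(p)}\to H^1_{\dR}\to H^0(\Omega^1)^{(p)}$ of the conjugate filtration.
\end{proof}

\subsection{The action of $X\times\hX$}

For $u\in V\otimes F$, the action $A\times M\to M$ defines a derivation $\iota_u$ of $H^*(M)$ of degree $-1$. Using the family $\{a\cdot\cE\}$, we see that it is computed on the polynomials in the $\theta_i(y)$ by
\begin{equation}\label{eq:iota}
\iota_u\theta_i(y)=\pm\theta_{i-1}(y\circ u),\qquad \theta_0(y)=y(v).
\end{equation}
In particular $\mu$ induces $u\mapsto\pm uv$ on $H_1$. We set
\[
L:=\mu^{-1}H_1(B,\Lambda)=\{u\in V\otimes F\mid uv\text{ is integral}\}.
\]
For $x\in v^\perp$ and $u,u'\in L$, we set
\[
b_x(u,u'):=\la x,uu'v\ra=\pm\iota_{u'}\iota_u\theta(x)\in F/\Lambda .
\]

\begin{lem}\label{lem:normal}
There is an automorphism of $H^*(X,\Lambda)$ which normalizes $V$, is a proper isometry on the even part, and sends $v$ to $r+a\varrho_X$ with $r\in\Lambda^\times$. In these coordinates,
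\[
v^\perp=H^2(X,\Lambda)\oplus\Lambda\delta,\quad \delta:=r-a\varrho_X,\qquad L/V\cong H_1(X,\Lambda)/n .
\]
For $\xi\in H^2(X,\Lambda)$, $b_{\xi+c\delta}$ is the alternating form $\xi/n$ on $L/V$, up to a fixed unit.
\end{lem}

\begin{proof}
We use the operators $1+uu'$, where $u,u'$ both lie in $H_1(X,\Lambda)$ or both lie in $H^1(X,\Lambda)$. Since $v$ is non-zero over $\kappa$, those of the first kind make its rank a unit. Those of the second kind then remove its $H^2$-component. We have $ra=-n$. For $u=(z,e)$ we get $uv=re+a\,\iota_z\varrho_X$, so $L=n^{-1}H_1\oplus H^1$. The non-zero values of the form on the summands are
\[
\la\xi,\iota_z\iota_{z'}v\ra=\pm a\,\xi(z,z'),\qquad
\la\xi,ee'v\ra=r\int\xi ee',\qquad
\la\delta,\iota_zev\ra=-\la\delta,e\iota_zv\ra=-n\,e(z).
\]
Only the first is non-integral on $L$.
\end{proof}

\section{Cohomologically trivial automorphisms}\label{sect:aut}

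Let $G(M)$ be the union of the components of the group scheme $\Aut(M)$ which act trivially on $H^1(M,\Q_\ell)$ and $H^2(M,\Q_\ell)$. It fixes an ample class, so it has finitely many components and its elements have finite order on $H^*(M)$ for every $\Lambda$. Traces on $H^i(M)$ do not depend on $\Lambda$ (\cite{KM} and specialization). Hence $G(M)$ acts trivially on $H^1(M)$ and $H^2(M)$ for every $\Lambda$.

\subsection{Deformation of automorphisms}

Let $p>0$, $R=\kk[[s]]$ and $R_j=R/(s^j)$. Let $\cX$ be a polarized deformation over $R$ of a normalized triple, and $\cM$ the relative moduli space. It is smooth and projective over $R$ \cite[\S\,5.2]{MYY}. We set $M_j:=\cM\otimes R_j$.

\begin{lem}\label{lem:form}
There is a closed relative $2$-form $\varpi$ on $\cM$ which restricts to Mukai's symplectic form on $M$, such that the following hold for all $j\geq1$.
\begin{enumerate}
\item[(1)] Give the ideal $(s^j)\subset R_{j+1}$ the trivial divided powers. If an $R_j$-automorphism of $M_j$ restricts to an element of $G(M)$, then it fixes the class of $\varpi$ in $H^2_{\crys}(M_j/R_{j+1})=H^2_{\dR}(M_{j+1}/R_{j+1})$.
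\item[(2)] The map $s^j:\mathbb H^2(M,\Omega^{\geq1})\to H^2_{\dR}(M_{j+1}/R_{j+1})$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega$ generate $H^0(\cX,\Omega^2)$. The integral of $-c_2(\cE)\omega$ along $\cX$ lies in $\mathbb H^2(\Omega^{\geq2})$. So it is a closed $2$-form on $\widetilde{\cM}$, and it descends to $\cM$. In characteristic zero, the integral of $\ch_2(\cE)\omega$ is up to sign Mukai's form $(e,e')\mapsto\int\omega\tr(ee')$ on $\Ext^1(E,E)$ \cite[\S\,10.3]{HL}. The term $c_1^2/2$ contributes the pull-back of an integral $2$-form on $\hX$. We apply this to a lifting of the closed fiber to characteristic zero. It follows that we obtain $\varpi$ by adding the pull-back of a $2$-form on $\widehat{\cX}$. It is non-degenerate by Serre duality.

Let $D$ be the $p$-adically completed divided power envelope of $W[s]\to R_j$. It is a local ring without $p$-torsion, and it maps to $R_{j+1}$ compatibly with divided powers. We represent $\mathbf R\Gamma_{\crys}(M_j/D)$ by a minimal complex $C^\bullet$ of finite free modules. By Proposition~\ref{prop:dR}, all classes of degree $\leq1$ in $C^\bullet\otimes\kk=H^*_{\dR}(M)$ come from $B$, so they lift to cocycles. By Nakayama's lemma the differentials on $C^0$ and $C^1$ vanish. Thus $s^j:H^2_{\dR}(M)\to H^2_{\dR}(M_{j+1}/R_{j+1})$ is injective. Since $H^1_{\dR}(M)\to H^1(M,\cO)$ is surjective by Proposition~\ref{prop:dR}, we get (2).

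We also see that $H^2_{\crys}(M_j/D)\subset C^2$ has no $p$-torsion. For $p^e\geq j$, the $e$-th Frobenius twist of $M_j$ and of its automorphism is obtained by base change from the closed fiber. The relative Frobenius is an isogeny on crystalline cohomology \cite[Thm.~1.3]{BO}. Hence an automorphism as in (1) acts trivially on $H^2_{\crys}(M_j/D)$.

It remains to see that the class of $\varpi$ comes from this group. Its pull-back to $\tM_{j+1}$ comes from $H^2_{\crys}(\tM_j/D)$, since Chern classes and the cohomology classes of abelian schemes lift to $D$. For the same reason $t$ lifts, by the formulas in Lemma~\ref{lem:theta-integral}. The Leray-Hirsch decomposition $H^2(\tM_j)=H^2(M_j)\oplus H^0(M_j)t$, over $D$ and over $R_{j+1}$, now gives the claim.
\end{proof}

\begin{prop}\label{prop:moser}
Let $\beta$ be a relative $1$-form on $\cM$, and set $\varpi':=\varpi+d\beta$. If $f\in G(M)$ satisfies $f^*\varpi=\varpi'$ on $M$, then $f$ extends to an automorphism of $\cM$ with $f^*\varpi=\varpi'$.
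\end{prop}

\begin{proof}
Assume that $f$ has been extended to $M_j$ with $f^*\varpi=\varpi'$. We cover $M_{j+1}$ by affine open sets $U_a$ and choose liftings $f_a:U_a\to M_{j+1}$. Two of them differ by $s^j\xi_{ab}$, where $\xi_{ab}$ is a vector field on $U_{ab}\cap M$. The crystalline pull-back is computed by Taylor expansion along $(f_a,f_b)$, and only the linear term survives, since the divided powers are trivial. Thus $f^*[\varpi]-[\varpi']$ is represented, up to signs, by the \v Cech-de Rham cocycle
\[
\bigl(f_a^*\varpi-\varpi',\ s^j\iota_{\xi_{ab}}\varpi',\ 0\bigr)
\]
with values in $s^j\Omega_M^{\geq1}$. This class vanishes by Lemma~\ref{lem:form}~(1). By Lemma~\ref{lem:form}~(2), the cocycle is the coboundary of $1$-forms $s^j\beta_a$. We write $\beta_a=\iota_{\xi_a}\varpi'$ and correct $f_a$ by $-s^j\xi_a$. The corrected liftings glue, and they pull $\varpi$ back to $\varpi'$. The resulting formal automorphism is algebraic by Grothendieck's existence theorem.
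\end{proof}

\begin{cor}\label{cor:deform}
\begin{enumerate}
\item[(1)] $H^0(M,\Omega^1)=\al^*H^0(B,\Omega^1)$, and $\Lie A\to H^0(M,T_M)$ is bijective.
\item[(2)] Every $f\in G(M)$ extends to $\cM$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $\beta$ be a $1$-form on $M$. We apply Proposition~\ref{prop:moser} to the constant deformation, $f=1$ and $s\beta$. We get an $R$-point of $\Aut^0(M)_{\mathrm{red}}$ which sends $\varpi$ to $\varpi+s\,d\beta$. Since $M$ is not ruled, this group is an abelian variety, so it acts trivially on $H^0(M,\Omega^2)$. Hence $d\beta=0$. Proposition~\ref{prop:dR} now gives the first claim.

An element $e\in\Lie\hX=H^1(X,\cO)$ gives the vector field $e\cdot1_E$, and $\varpi(e\cdot1_E,e')=\int\omega\,e\tr(e')$. The trace is the differential of the determinant. So contraction with $\varpi$ maps $\Lie\hX$ onto the $1$-forms pulled back from $\hX$. The Fourier transform preserves Serre duality and exchanges the factors of $A$ and of $B$, so the same holds for $\Lie X$. Thus $\Lie A\to H^0(T_M)\cong H^0(\Omega^1)$ is a surjection of four-dimensional spaces.

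(2) By Lemma~\ref{lem:form}, the form $f^*\varpi-\varpi$ on $M$ vanishes in $\mathbb H^2(M,\Omega^{\geq1})$. So it is the differential of a global $1$-form, hence zero. We apply Proposition~\ref{prop:moser} with $\beta=0$.
\end{proof}

\subsection{Reduction to the Hilbert scheme}

We consider the condition
\begin{itemize}
\item[$(\star)$] $A\to G(M)$ is bijective on $\kk$-points.
\end{itemize}
It is invariant under extensions of algebraically closed fields. It is also invariant under the birational maps of Fact~\ref{fct:FM}~(1). Indeed they are equivariant for the actions of $A$ and $A'$, they identify $H^1$ and $H^2$, and a birational automorphism fixing an ample class is regular.

\begin{lem}\label{lem:star-hilb}
$(\star)$ holds for $M=\hX\times X^{[n]}$.
\end{lem}

\begin{proof}
The injectivity is clear. An element $f\in G(M)$ preserves the class of the curves contracted by the Hilbert-Chow morphism, so it preserves the open set $U$ of reduced subschemes. The group $\pi_1(U)$ is an extension of $\mathfrak S_n$ by $\pi_1(\hX\times X^n)$, and this subgroup consists of the elements with open centralizer. Hence $f$ lifts to an automorphism $\widetilde f$ of the variety $\hX\times X^n$ normalizing $\mathfrak S_n$.

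The linear part of $\widetilde f$ preserves the projection to $\hX$, the sum map to $X$, and the classes $\sum_ip_i^*\xi$ for $\xi\in H^2(X,\Q_\ell)$. The common radical of these forms is $H_1(\hX)$. So the linear part is $1\times T$ with $T\in\Aut(X^n)$. For non-degenerate $\xi,\xi'$, the operators $\xi^{-1}\xi'$ commute with $T$, and they generate the endomorphism algebra of $H_1(X,\Q_\ell)$. Thus $T$ is an orthogonal matrix with entries in $\Z$. It preserves the sum, so it is a permutation. We may therefore assume that $\widetilde f$ is a translation. As it normalizes $\mathfrak S_n$, it is diagonal, and $f\in A$.
\end{proof}

\begin{lem}\label{lem:special}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field $\kk$ of positive characteristic. Let $\cM$ be the moduli space for a polarized deformation over $R$ of a normalized triple. If $(\star)$ holds for the closed fiber, then it holds for the geometric generic fiber. The converse holds if $R=\kk[[s]]$.
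\end{lem}

\begin{proof}
Set $\mathcal A:=\cX\times\widehat{\cX}$. Suppose that an automorphism of $\cM$ restricts to the action of $a\in A$ on $M$. Then it is the action of a section of $\mathcal A$ lifting $a$. Indeed at each infinitesimal step the error is a vector field on $M$, which we remove by Corollary~\ref{cor:deform}~(1).

Since $M$ is not ruled, an element of $G$ of the geometric generic fiber extends to $\cM$ after a finite extension of $R$ \cite{MM}. If $(\star)$ holds for $M$, it thus comes from $\mathcal A$. The kernel of the action of $\mathcal A$ is proper with trivial closed fiber, so it is trivial.

Conversely, let $R=\kk[[s]]$ and assume $(\star)$ for the generic fiber. An element of $G(M)$ extends to $\cM$ by Corollary~\ref{cor:deform}~(2), so it comes from $A$. If $a\in A$ acts trivially, then it lifts to a section acting trivially, so $a=0$.
\end{proof}

\begin{thm}\label{thm:aut}
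$A\to G(M)$ is an isomorphism of group schemes. In particular $\Aut^0(M)=A$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:model} we may assume that the triple is normalized. By Corollary~\ref{cor:deform}~(1) it suffices to prove $(\star)$. Spreading out and using Lemma~\ref{lem:special}, we may assume that $\kk=\overline{\mathbb F}_p$. Then $\rk\NS(X)$ is even by Tate's theorem. By Lemma~\ref{lem:model} we may assume that $(H^2)=2d$ with $4d>(\rk v)^2n$.

Let $X_0$ be a product of two non-isogenous elliptic curves with fiber classes $e,e'$, and set $H_0:=e+de'$. Replacing $H$ by $H_0$ in $v$, we get a normalized triple $(X_0,H_0,v_0)$. The lattice $A^*_{\alg}(X_0)$ is the lattice of integral $2\times2$ matrices with the determinant form. By the theory of elementary divisors, there is an isotropic $u$ with $\la u,v_0\ra=-1$. Fact~\ref{fct:FM}~(1), (2) and Lemma~\ref{lem:star-hilb} show that $(\star)$ holds for this triple.

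The moduli space of abelian surfaces over $\overline{\mathbb F}_p$ with a primitive polarization of square $2d$ is irreducible, also for $p\mid d$ (de Jong \cite{dJ}). So $(X,H)$ and $(X_0,H_0)$ are fibers of a family of normalized triples over a smooth connected curve. We apply Lemma~\ref{lem:special} at these two points.
\end{proof}

\section{Birational maps of the moduli spaces}\label{sect:bir}

\subsection{The wall crossing behavior}

Over $\C$, the results of this subsection are essentially contained in \cite{Y3}.

\begin{lem}\label{lem:count}
Let $x$ be general and $x_0\in P^+(v)$. Assume that all objects of $M_x(v)$ are $\sigma_{x_0}$-semi-stable. Let $D\subset M_x(v)$ be an irreducible closed subset of codimension $\leq1$ containing no $\sigma_{x_0}$-stable object. Then one of the following holds.
\begin{enumerate}
\item[(i)] A general point of $D$ lies on a curve $C\subset D$ such that $\al(C)$ is a point and $(\theta(x_0),C)=0$.
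\item[(ii)] A general object of $D$ has a stable factor whose Mukai vector $u$ satisfies $\la u^2\ra=0$ and $\la u,v\ra=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v_1,\dots,v_m$ be the Mukai vectors of the stable factors of the geometric generic object of $D$. After a generically finite base change, these factors define a map to a space of dimension at most
\[
\sum_i(\la v_i^2\ra+2)=2n+2m-2\sum_{i<j}\la v_i,v_j\ra .
\]
If $\sum_{i<j}\la v_i,v_j\ra\geq m$, this is less than $\dim D$. Then the fibers contain curves of $S$-equivalent objects, and (i) holds.

The $v_i$ lie in the closure of one positive cone of the hyperbolic space $x_0^\perp$. So $\la v_i,v_j\ra\geq0$, with equality only for proportional isotropic vectors. Thus the pairs with $\la v_i,v_j\ra>0$ form a connected complete multipartite graph. If the sum is less than $m$, then this graph is a star and all its edges have pairing $1$. One of its leaves is isotropic; for $m=2$ this follows from $\la v_1^2\ra\la v_2^2\ra\leq1$. Hence (ii) holds.
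\end{proof}

\begin{prop}\label{prop:wall}
Let $f:M\dashrightarrow M'$ be a birational map, and let $x\in v^\perp_{\alg}\otimes\Q$ be such that $f_*\theta(x)$ is ample relative to $B'$. Then $x\in P^+(v)$. If $x$ is general, then $M$ and $M_x(v)$ parametrize the same objects outside subsets of codimension $\geq2$, and $f$ extends to an isomorphism $M_x(v)\to M'$.
\end{prop}

\begin{proof}
The map $f$ identifies the Albanese varieties. Let $M=M_h(v)$ and $x_t:=(1-t)h+tx$. Let $t_0\in(0,1]$ be maximal such that for all $t<t_0$ we have $x_t\in P^+(v)$, and $M_{x_t}(v)$ agrees with $M$ in codimension one whenever $x_t$ is general. We compute volumes on the generic fiber of $\al$. For such general $x_t$, \eqref{eq:fujiki} and \eqref{eq:ample} give
\[
n(2n-3)!!\,\la x_t^2\ra^{n-1}=\vol\theta(x_t)\geq t^{2n-2}\vol\theta(x),
\]
and $\vol\theta(x)>0$. Hence $x_{t_0}\in P^+(v)$.

Assume that $t_0<1$, and let $M_\pm$ be the moduli spaces on the two sides of $t_0$. Suppose that the locus of strictly $\sigma_{x_{t_0}}$-semi-stable objects in $M_-$ contains a divisor $D$. We may assume that $D$ satisfies Lemma~\ref{lem:count}~(i). Indeed in case (ii), a Fourier-Mukai functor identifies $M_-$ with $\hX_1\times X_1^{[n]}$, so that the stable factors become a line bundle and points \cite[Lem.~5.1.3, Prop.~5.1.4]{MYY}, and we take the Hilbert-Chow divisor. By \eqref{eq:ample}, the curves $C$ satisfy $(\theta(x_t),C)>0$ for $t$ slightly less than $t_0$. Hence $(\theta(x),C)<0$. But up to a class from $B$, $\theta(x)$ is the transform of an ample class, so it is non-negative on curves covering a divisor. This is a contradiction.

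Thus the $\sigma_{x_{t_0}}$-stable locus has a complement of codimension $\geq2$ in $M_-$. It is open in $M_+$, and $M_-\dashrightarrow M_+$ is an isomorphism in codimension one. So the same holds in $M_+$, contrary to the choice of $t_0$. Hence $t_0=1$. Finally $M_x(v)\dashrightarrow M'$ identifies relatively ample classes, so it is an isomorphism.
\end{proof}

\subsection{Construction of Fourier-Mukai functors}\label{subsect:construct}

Let $f:M\to M'$ be an isomorphism. By Proposition~\ref{prop:integral}, its action on $H^2(M)/H^2(B)$ gives an algebraic system of isomorphisms $\gamma_f:v^\perp\to v'^\perp$. By \eqref{eq:fujiki}, $\gamma_f$ multiplies the quadratic form by a root of unity. Since $\gamma_f(h)\in P^+(v')$ by Proposition~\ref{prop:wall}, it is an isometry. By Theorem~\ref{thm:aut}, $f$ also gives an isomorphism $g:A\to A'$. We have $g(L)=L'$, as $f$ identifies the Albanese varieties. Since $f_*\theta(x)-\theta(\gamma_fx)\in H^2(B',\Lambda)$, we get
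\begin{equation}\label{eq:glue}
b_{\gamma_fx}(gu,gu')=b_x(u,u'),\qquad x\in v^\perp,\ u,u'\in L .
\end{equation}

\begin{prop}\label{prop:construct}
There is an isomorphism $f_1:M\to M'$ with $\gamma_{f_1}=\gamma_f$ which is given by a Fourier-Mukai functor in codimension one.
\end{prop}

\begin{proof}
We extend $\gamma_f$ to algebraic isometries $\gamma_\pm:H^{\ev}(X)\to H^{\ev}(X')$ by $v\mapsto\pm v'$. Exactly one of them is proper, and it is the same one for all $\Lambda$. To see this, take an isogeny $j:X\to X'$, which exists since $B\cong B'$. Then $\gamma_\pm$ is proper if and only if $\det(j^*\gamma_\pm)=(\deg j)^4$, and this determinant is expressed by intersection numbers. Let $\gamma$ be the proper extension. We shall show that it is integral.

We use the coordinates of Lemma~\ref{lem:normal} on both sides. The lattice $H^{\ev}(X,\Lambda)$ is generated by $v$, $v^\perp$ and $(v-\delta)/2n$. Since $\delta/2n$ lies in the dual of $v^\perp$, we can write $\gamma_f(\delta)=\lambda\delta'+2n\xi$ with $\xi\in H^2(X',\Lambda)$. Comparing squares, we get $\lambda^2-1=2n(\xi^2)\in4n\Lambda$. As $\Lambda$ is a discrete valuation ring, $\lambda\equiv\epsilon\bmod 2n$ for a sign $\epsilon$. Then $\gamma_\epsilon$ is integral. If $n$ is a unit, both signs work and we are done.

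Assume that $n$ is not a unit. Over $\kappa$, both $v$ and $\delta$ span $H^0$, and $\gamma_\epsilon$ induces an isomorphism of the spaces $v^\perp/v=H^2\otimes\kappa$. By \eqref{eq:glue} and Lemma~\ref{lem:normal}, it is a multiple of the exterior square of an isomorphism of the spaces $H^1\otimes\kappa$. So for $0\neq z\in H_1\otimes\kappa$, the subspace $\iota_zH^{\odd}=H^0\oplus\wedge^2\ker z$ is mapped to a subspace of the same form. Hence $\gamma_\epsilon$ is proper, that is, $\gamma=\gamma_\epsilon$.

By Proposition~\ref{prop:torelli} and a shift, there is a Fourier-Mukai functor $\Phi$ which induces $\pm\gamma$ and sends $v$ to $v'$. It gives an isomorphism $M=M_h(v)\to M_{\gamma_f(h)}(v')$, which acts on the classes $\theta(x)$ by $\pm\gamma_f$. The sign is $+$ by \eqref{eq:ample}, since $\gamma_f(h)\in P^+(v')$. We apply Proposition~\ref{prop:wall} to the identity of $M'$ and to $\gamma_f(h)$. It gives an isomorphism $M_{\gamma_f(h)}(v')\to M'$ which is the identity on objects in codimension one.
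\end{proof}

For a homomorphism $\psi:B\to A$, we set $S_\psi(E):=\psi(\al(E))\cdot E$. This morphism covers the endomorphism $1+\mu\psi$ of $B$, and it is an automorphism of $M$ if $1+\mu\psi$ is invertible. By the K\"unneth formula on $A\times M$, it acts trivially on $H^2(M)/H^2(B)$.

\begin{prop}\label{prop:shear}
Let $f$ be an automorphism of $M$ with $\gamma_f=1$. Then $f=(\pm1_X)^*\circ a\circ S_\psi$ for some $a\in A$ and $\psi\in\Hom(B,A)$.
\end{prop}

\begin{proof}
We first show that $(g-1)L\subset V$ for all $\Lambda$, after composing $f$ with $(-1_X)^*$ if necessary. If $n=2$, then by \eqref{eq:glue} $g$ preserves all alternating forms on $L/V\cong(\Lambda/2)^4$. So it acts there by a scalar with square $1$, hence trivially.

Let $n\geq3$. By Fact~\ref{fct:char0}~(3), $f$ acts on $\overline H{}^3$ by a sign. This sign is determined by the traces on $H^1(M)$ and $H^3(M)$, so it does not depend on $\Lambda$. For $s\in H^1(B,\Lambda)$ we set
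\[
\zeta_s:=\theta_3(s)-\theta_2(y_0)\theta_1(s).
\]
This is an integral class on $M$ by \S\,\ref{subsect:taut}, and these classes span $\overline H{}^3$. The involution $(-1_X)^*$ acts on them by $-1$. So we may assume that $f$ is trivial on $\overline H{}^3$. By Proposition~\ref{prop:integral}~(3),
\[
f^*\zeta_s-\zeta_s=\sum_i\theta(x_i)\,\al^*s_i+\al^*\beta
\]
with integral $x_i$. Let $u\in L$ and $w:=gu-u$. We apply $\iota_u$ and work modulo $H^2(B)$. The right hand side gives an element of $\theta(v^\perp)$. The left hand side gives $\iota_w\zeta_s$, because $\iota_uf^*=f^*\iota_{gu}$ and $\gamma_f=1$. By \eqref{eq:iota} we get
\[
s\circ w\in H^{\ev}(X,\Lambda)+Fy_0\qquad\text{for all }s .
\]
If $w\notin V$, then the primitive multiple of $w$ acts from $H^{\ev}\otimes\kappa$ to $H^{\odd}\otimes\kappa$ with rank at most one. But every non-zero element of $V\otimes\kappa$ has rank at least four. Hence $w\in V$.

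Therefore $g=1+\psi\mu$ for a homomorphism $\psi:B\to A$. The linear part of the action of $f$ on $B$ is $1+\mu\psi$, so $S_\psi$ is an automorphism. Now $fS_\psi^{-1}$ acts trivially on $H^1(M)$ and on $H^2(M)/H^2(B)$, and it commutes with $A$. So it preserves the kernel of the restriction $H^2(M)\to H^2(A)$ to an orbit, which is a complement of $H^2(B)$. Thus $fS_\psi^{-1}\in G(M)$, and Theorem~\ref{thm:aut} gives the claim.
\end{proof}

\subsection{The main theorem}

From now on $\kk$ is arbitrary.

\begin{thm}\label{thm:main}
Let $(X,H,v)$ and $(X',H',v')$ be triples over a field $\kk$, and $f:M_H(v)\dashrightarrow M_{H'}(v')$ a birational map over $\kk$.
\begin{enumerate}
\item[(1)] Assume that $\la v^2\ra\geq6$. Then there are a Fourier-Mukai functor $\Phi$ from $\D(X)$ to $\D(X')$ and a homomorphism $\psi:X\times\hX\to X'\times\hX'$, both defined over $\kk$, with the following property. For all $E$ outside a closed subset of codimension $\geq2$, $\Phi(E)$ is an $H'$-stable sheaf with Mukai vector $v'$, and
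\[
f(E)=\psi(\al(E))\cdot\Phi(E).
\]
The pair $(\Phi,\psi)$ is unique up to isomorphism.
\item[(2)] If $\la v^2\ra=4$, then such a pair exists over a separable extension of $\kk$ of degree at most two.
\end{enumerate}
\end{thm}

\begin{proof}
We first assume that $\kk=\overline\kk$. The classes $x$ in Proposition~\ref{prop:wall} form a non-empty open set, so we can take a general one. By Lemma~\ref{lem:model} we may then assume that $f$ is an isomorphism. By Propositions~\ref{prop:construct} and \ref{prop:shear}, $f$ is the composite of some $S_\psi$ and of maps given by Fourier-Mukai functors in codimension one. The latter are equivariant by Fact~\ref{fct:FM}~(3), and they are affine on the Albanese varieties. Absorbing the constants into $\Phi$, we get a pair $(\Phi,\psi)$.

Two pairs differ by a Fourier-Mukai functor $\Phi_0$ of $\D(X)$ which agrees in codimension one with an automorphism $S_{\psi_0}$. So $\Phi_0$ fixes $v$, and it acts on $v^\perp$ by $1$ or $-1$ according as it is covariant or contravariant. The second case contradicts Lemma~\ref{lem:FM-integral}. Hence $\Phi_0$ is an equivalence acting trivially on $H^{\ev}(X)$. It sends point sheaves to shifts of point sheaves by Fact~\ref{fct:stab}~(2), so $\Phi_0=a\circ(\pm1_X)^*$. On $B$ we get $\pm1=1+\mu\psi_0$. The sign determines $\psi_0$, and then $a$ by Theorem~\ref{thm:aut}. The sign $+$ gives $\psi_0=0$ and $a=0$. The sign $-$ implies $2L\subset V$, so $n=2$ by Lemma~\ref{lem:normal}.

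Thus over $\overline\kk$ there is one pair if $n\geq3$, and there are at most two if $n=2$. The group $\Aut(\overline\kk/\kk)$ permutes them, and the theorem follows from Proposition~\ref{prop:descent}.
\end{proof}

\begin{cor}\label{cor:main}
Assume that $\la v^2\ra\geq6$, or that $\la v^2\ra=4$ and $\kk$ is separably closed. Then the following conditions are equivalent.
\begin{enumerate}
\item[(i)] $M_H(v)$ and $M_{H'}(v')$ are birational over $\kk$.
\item[(ii)] A Fourier-Mukai functor over $\kk$ sends $v$ to $v'$.
\item[(iii)] A Fourier-Mukai functor over $\kk$ induces an isomorphism in codimension one $M_H(v)\dashrightarrow M_{H'}(v')$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, (i) implies (iii), and (iii) implies (ii). For an equivalence, (ii) implies (i) by Fact~\ref{fct:FM}~(1). So it remains to show that $M_H(v)$ and $M_H(\pm v^\vee)$ are birational. If $\rk v=0$, we use $E\mapsto E^\vee[1]$. If $\xi:=c_1(v)/\rk v$ lies in $\NS(X_{\overline\kk})$, then $2\xi\in\NS(X)$ and $v^\vee=ve^{-2\xi}$.

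In the remaining case it suffices to show that a general member of $M$ is a $\mu$-stable vector bundle. This means that it is $\sigma_{x_0}$-stable for $x_0=\pm(0,H,(H,\xi))$. If not, we apply Lemma~\ref{lem:count} to $D=M$. Case (i) is impossible, since $\theta(x_0)$ is nef and big on the generic fiber of $\al$. In case (ii), $u$ lies in $\Q v+\Q\varrho_X$, as $H$ is general. Then the integral vectors of this plane form a unimodular lattice. So one of them has rank one, which forces $\xi\in\NS(X_{\overline\kk})$.
\end{proof}

\begin{rem}
If $\Phi$ is as in (iii), then $E\mapsto\psi(\al(E))\cdot\Phi(E)$ is birational exactly when it induces an isomorphism $B\to B'$. So the theorem describes all birational maps. The factor $\psi$ is needed: every non-zero homomorphism $X\to\hX$ gives an automorphism $S_\psi$ of $\hX\times X^{[n]}$.
\end{rem}

\subsection{The cases $\la v^2\ra=2$ and $\la v^2\ra=4$}

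\begin{ex}\label{ex:2}
Let $(X,H)$ be a complex principally polarized abelian surface with $\NS(X)=\Z H$. The vectors $v=(1,0,-1)$ and $v'=(0,H,2)$ have square $2$, so both moduli spaces are isomorphic to $X\times\hX$ \cite{Y1}. We have $\la v,\varrho_X\ra=-1$, while $v'$ has even pairing with all Mukai vectors. Hence no Fourier-Mukai functor sends $v$ to $v'$.
\end{ex}

\begin{ex}
We construct abelian surfaces $X,X'$ over a number field $\kk$ such that $\hX\times X^{[2]}\cong\hX'\times X'^{[2]}$, while $\D(X)$ and $\D(X')$ are not equivalent over $\kk$.

Let $O=\Z[\sqrt{-6}]$. The ideal $I=(3,\sqrt{-6})$ has norm $3$ and is not principal. We set $C=\C/O$ and $C'=\C/I$, and take $\kk$ over which these curves and all endomorphisms of $C\times C'$ are defined. The element $3\in I=\Hom(C,C')$ is an isogeny $j$ of degree $3$. Let $Y$ be the quotient of $C\times C'$ by the graph of $j$ on $C[2]$. It has a principal polarization which pulls back to twice the product polarization, and we identify $Y\times\widehat Y$ with $Y^2$. Let $\tau$ be the involution $(1,-1)$ of $Y$. Let $X$ and $X'$ be the twists of $Y$ by $\tau$ and $-\tau$ along a quadratic extension of $\kk$.

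The matrix
\[
Q=\begin{pmatrix}3&2\sqrt{-6}\\4\sqrt{-6}&-15\end{pmatrix}
\]
has determinant $3$, so it is an isomorphism $C^2\to C'^2$. It agrees with $j\times j$ on $C[2]^2$ and on $C[4]\times0$. Hence $(x,y)\mapsto(Q^{-1}y,Qx)$ induces an automorphism $g$ of $Y^2$ which anticommutes with $\tau$ and fixes $Y[2]\times0$. This subgroup is $\ker\mu$ for $v=(1,0,-2)$, so $g=1+\psi\mu$. We take $E_0=[\cO_Y]-2[\cO_0]$. Then $(-1_Y)^*$ is the identity on $\al^{-1}(0)$, and $S_\psi(a\cdot E)=g(a)\cdot E$ for $E\in\al^{-1}(0)$. So $S_\psi$ conjugates the action of $\tau$ on $\widehat Y\times Y^{[2]}$ to that of $-\tau$. This gives the isomorphism of the twists.

An equivalence over $\kk$ would give an automorphism of $Y^2$ which anticommutes with $\tau$ and preserves $J$, by Fact~\ref{fct:FM}~(3). It restricts to an isomorphism $U:C^2\to C'^2$ with ${}^t\overline UJU=3J$. Since ${}^tUJU=(\det U)J$, the matrix $\overline U$ is proportional to $U$. So the entries of $U$ are rational multiples of one number, and they generate a principal ideal. But they generate $I$, which is a contradiction.
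\end{ex}

\section{Appendix}\label{sect:app}

\subsection{Fourier-Mukai functors and base change}

\begin{prop}\label{prop:descent}
Let $f$ be as in Theorem~\ref{thm:main}, and $(\Phi,\psi)$ a pair for $f$ over $\overline\kk$. If the pair is fixed by $\Aut(\overline\kk/\kk)$ up to isomorphism, then it is defined over $\kk$.
\end{prop}

\begin{proof}
Homomorphisms of abelian varieties are defined over the separable closure, so $\psi$ is defined over $\kk$. Up to shift, the kernel of the covariant part of $\Phi$ is a simple sheaf on $(X\times X')_{\overline\kk}$. Its orbit map from $A'$ to the algebraic space of simple sheaves is an open immersion. Indeed the equivalence reduces this to the case of $\cO_\Delta$, where the orbit map is a monomorphism and $\dim\Ext^1(\cO_\Delta,\cO_\Delta)=4$. The orbit is invariant, so it is an $A'$-torsor $T$ over $\kk$.

For $z\in T$, let $\Phi_z$ be the corresponding functor. The equality $f(E)=\psi(\al(E))\cdot\Phi_z(E)$ on a dense open subset of $M$ defines a closed subscheme of $T$ over $\kk$. Over $\overline\kk$ it is a torsor under the kernel of $A'\to\Aut(M')$, which is the trivial group scheme by Theorem~\ref{thm:aut}. So it is a $\kk$-point. Hence the kernel of $\Phi$ descends to a sheaf twisted by a class $\alpha\in\operatorname{Br}(\kk)$.

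The complexes $E_1=\Phi(\cO_X)$ and $E_2=\Phi(\cO_0)$ are $\alpha$-twisted, and $\chi(E_1,E_2)=1$. The determinant of $E_1$ is a $\kk$-point of the Picard scheme of $X'$. It comes from a line bundle, since $X'$ has a rational point. So there is an untwisted class $G\in K(X')$ with $v(G)=v(E_1)$. Then $\mathbf R\Hom(G,E_2)$ is an $\alpha$-twisted class of rank one on $\operatorname{Spec}\kk$. Therefore $\alpha=0$.
\end{proof}

\end{document}
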